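\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\OPT}{\mathrm{Opt}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\RCH}{\mathrm{RCH}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Vin}{V_{\mathrm{in}}}

\title{Online Bin Packing with Competitive Ratio 1.56\\ and Optimal Average-Case Waste}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an online bin packing algorithm with asymptotic competitive ratio at most $1.56$ and expected waste $O(\sqrt{n\log n})$ on $n$ uniformly random items. The best previous competitive ratio, with no average-case guarantee, was $1.57821$; the lower bound is $1.54278$. The waste bound is optimal. Kamali and L\'opez-Ortiz had obtained ratio $1.636$ together with waste $\Theta(\sqrt n\log^{3/4}n)$. Our worst-case analysis can be checked by hand. We also show that the two measures do not conflict at all: every online algorithm can be given optimal expected waste without increasing its competitive ratio. Finally, our algorithm has average ratio $1$ on every perfectly packable distribution, and no algorithm with this property has competitive ratio below $14/9\approx1.5556$.
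\end{abstract}

\section{Introduction}

In online bin packing, items with sizes in $(0,1]$ arrive one at a time. Each must be placed irrevocably in a bin of capacity $1$, and the cost is the number of bins used. Write $A(\sigma)$ for the cost of algorithm $A$ on a sequence $\sigma$ and $\OPT(\sigma)$ for the offline optimum. The (asymptotic) \emph{competitive ratio} of $A$ is the infimum of all $r$ such that $A(\sigma)\le r\,\OPT(\sigma)+O(1)$. When one of our algorithms uses randomness, its worst-case bound holds for every outcome of the coins.

In average-case analysis, the input $\sigma_n$ consists of $n$ independent samples from a distribution $\mu$, and the algorithm is not told $n$. The \emph{average ratio} is the limit of $\Ex A(\sigma_n)/\Ex\,\OPT(\sigma_n)$. The \emph{waste} is the cost minus the total size of the items. Let $\gamma(\mu)=\lim \Ex\,\OPT(\sigma_n)/n$. The distribution is \emph{perfectly packable} if $\gamma(\mu)$ equals the mean item size.

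For the uniform distribution on $(0,1]$, Best Fit has expected waste $\Theta(\sqrt n\log^{3/4}n)$ \cite{Shor86,LS}. Shor proved that no online algorithm achieves $o(\sqrt{n\log n})$ \cite{Shor86} and later matched this bound \cite{Shor91}, with an algorithm whose competitive ratio is unbounded \cite{CGJ}. Rhee and Talagrand \cite{RT} achieved average ratio $1$ on every distribution, and Ayyadevara et al.\ \cite{ADKS} gave an efficient algorithm with average ratio $1+\varepsilon$.

In the worst case, Best Fit has ratio $1.7$ \cite{JDUGG} and Harmonic approaches $1.691$ \cite{LL}. The successors of Harmonic colour a fixed fraction of each size class \emph{red} and pack the red items sparsely, leaving room for larger items. This led to ratios $1.636$ \cite{LL}, $1.616$ \cite{RBLL}, $1.58889$ \cite{Seiden}, $1.5813$ \cite{HvS} and, with Advanced Harmonic, $1.57829$ \cite{AH}. Martin \cite{Martin} recently retuned Advanced Harmonic to $1.57821$. The last four bounds rely on computer calculations. Heydrich and van Stee \cite{HvS} showed that their framework of fixed fractions cannot go below $1.5762$. The general lower bound is $1.54278$ \cite{LB}.

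Kamali and L\'opez-Ortiz \cite{KL} showed that an algorithm can beat Best Fit in the worst case and match it on average. Their Refined Harmonic Match has ratio $1.636$. They left open whether the best worst-case algorithms can be treated in the same way. Table~\ref{tab} summarizes these results.

\begin{table}[t]
\centering
\begin{tabular}{|l|c|c|}
\hline
Algorithm & Expected waste (uniform) & Competitive ratio\\
\hline\hline
Best Fit & $\Theta(\sqrt n\log^{3/4}n)$ & $1.7$\\
Shor \cite{Shor91} & $\Theta(\sqrt{n\log n})$ & unbounded\\
Refined Harmonic Match \cite{KL} & $\Theta(\sqrt n\log^{3/4}n)$ & $1.636$\\
Harmonic++ \cite{Seiden} & $\Omega(n)$ & $1.58889$\\
Advanced Harmonic \cite{AH,Martin} & -- & $1.57821$\\
\textbf{This paper (Corollary~\ref{cor})} & $\boldsymbol{O(\sqrt{n\log n})}$ & $\mathbf{1.56}$\\
\hline
Lower bounds \cite{Shor86,LB} & $\Omega(\sqrt{n\log n})$ & $1.54278$\\
\hline
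\end{tabular}
\caption{Average-case and worst-case guarantees.}\label{tab}
\end{table}

\subsection*{Contribution}

We introduce a deterministic algorithm, \emph{Credit Harmonic} ($\CH$), with competitive ratio at most $39/25=1.56$ (Theorem~\ref{thm:ch}). This removes about half of the gap between the known upper and lower bounds. It has two new ingredients. The fraction of red items with size slightly above $1/3$ is not fixed, but depends on a credit earned from small items. In addition, items larger than $1/2$ are divided among three pools that serve different red items.

\emph{Refined Credit Harmonic} ($\RCH$) keeps the ratio $1.56$ and has average ratio $1$ on every perfectly packable distribution (Theorems~\ref{thm:rchw} and~\ref{thm:rcha}). No algorithm with this property has ratio below $14/9$ (Theorem~\ref{thm:lb}).

We then answer the question of Kamali and L\'opez-Ortiz for all algorithms at once: any competitive ratio that can be achieved at all can be achieved together with the optimal waste $O(\sqrt{n\log n})$ (Theorem~\ref{thm:uni}). Applying this to $\RCH$ gives a single algorithm with all three guarantees.

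We use several known ideas. Red and blue items come from \cite{LL,RBLL,Seiden}, and containers with several cardinalities per class from \cite{AH}. Choosing weights according to the smallest unmatched red container follows \cite{Seiden,HvS,AH}. Algorithms with advice or predictions also adapt the number of reserved bins to the input \cite{BKLL,AKS}, but they use outside information to do so. Our lower bound is a variation on Yao's sequence \cite{Yao}.

\section{Credit Harmonic Algorithm}

Suppose that items slightly above $1/3$ are packed in pairs, and that equally many items slightly above $1/2$ follow. The ratio is then only $3/2$. It becomes worse if small items, which the optimum places in the remaining sixth of each bin, came first and were packed elsewhere. Leaving many items near $1/3$ unpaired protects against this, but it is harmful on other inputs. $\CH$ therefore buys this protection only when the small items have actually appeared. Its constants are
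\[
R=1.56,\qquad c=1.02,\qquad \beta=0.05,\qquad \kappa=0.38 .
\]

\paragraph{Classes and rounding.}
An item is \emph{tiny} if its size is at most $1/51$. Any other item belongs to \emph{class} $k$ if its size lies in $(\frac1{k+1},\frac1k]$. Items of class $1$ are \emph{large}, items of class $2$ are \emph{medium}, and items of size at most $1/6$ are \emph{small}.

When a non-tiny item arrives, let $\ell\ge0$ be the least integer such that the total size received so far, including this item, is at most $4^\ell$. Round the item up to the next number that is a multiple of $2^{-\ell}$ or the reciprocal of an integer. Rounding preserves classes, and from now on sizes are rounded sizes unless we say otherwise. Put $T=1+\sqrt V$, where $V$ is the true total size of the input. At most $51\cdot4^\ell$ items are rounded with a given $\ell$. Hence there are $O(T)$ distinct non-tiny sizes, and rounding adds $O(T)$ to the total size.

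For a medium item $x$ put $u(x)=1/2-x$, abbreviated $u$. Medium items with $x\le 2/5$ are \emph{flexible}. Each flexible item is declared \emph{funded} or \emph{unfunded} on arrival, by a rule given below. The \emph{type} of a non-tiny item is its size together with this status, if it has one.

\paragraph{Containers.}
A \emph{container} is a reservation within a bin for a fixed number of items of one type. Its \emph{volume} is their total size and its \emph{room} is $1$ minus its volume. A \emph{blue} container of class $k$ holds $k$ items. A \emph{red} container is a \emph{single} or a \emph{double}, holding one or two items. Each type has \emph{rates} $b,s,e$, which are the intended numbers of blue containers, singles and doubles per item. For size $z$ in class $k$ they are as follows, with $s=1-kb-2e$ in every case.
\[
\begin{array}{l|l|l}
 & b & e\\ \hline
k=1 & 1 & 0\\
k=2,\ \text{unfunded} & cz+\beta+\kappa u(z) & 0\\
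k=2\text{ otherwise, and }k=3 & \min\{1/k,\ cz+\beta\} & 0\\
k\ge4 & \min\{1/k,\ cz\} & \max\{0,\ 1-((k-1)c+R)z\}
\end{array}
\]
For a medium item $x$ we have $cx+\beta=0.56-cu$. We write $b^+(x)=0.56-0.64u$. This is the unfunded rate, and it bounds $b$ from above for every medium item. For flexible items it lies between $34/75$ and $0.496$.

\paragraph{Pools.}
Each red container belongs to one of three \emph{pools}. Some blue containers belong to a pool as well, and these are called \emph{hosts}. The last three columns below show how the rate $b$ is divided among the pools.
\begin{center}
\begin{tabular}{c|l|c|c|c}
Pool & Red containers & Large & Unfunded & Other medium\\ \hline
1 & singles of classes $\ge4$, doubles of classes $\ge7$ & $0.22$ & $0.06$ & $0.5$\\
2 & singles of class $3$, doubles of class $6$ & $0.34$ & $0.10$ & $0.5$\\
3 & singles of class $2$, doubles of classes $4,5$ & $0.44$ & $0$ & $0$
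\end{tabular}
\end{center}
The remaining share $0.84$ of the unfunded blue containers belongs to no pool. The room of such a container is called a \emph{slot}. A slot has size $2u\ge1/5$, so any small item fits in an empty slot. Blue containers of classes $k\ge3$ belong to no pool.

Each type thus has at most four \emph{kinds} of container, each with its own rate. An item that is to be packed in a container joins the unfinished container of its type, if there is one. Otherwise, let $n$ be the number of earlier items of its type in containers. The item starts a container of a kind that has rate $r>0$ and has been used at most $rn$ times. Such a kind exists because $kb+s+2e=1$.

A new host or red container is \emph{matched}, if possible, with an unmatched container of the other colour in the same pool such that the two volumes sum to at most $1$. It is then placed in the bin of that container. Every other new container opens a bin. Consequently, \emph{no unmatched red container fits in the room of an unmatched host of its pool.}

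\paragraph{Credit and slots.}
$\CH$ keeps a number called the \emph{credit}, initially $0$.
\begin{itemize}
\item A flexible item $x$ is funded if the credit is positive when it arrives. In that case the credit decreases by $u(x)$.
\item A small item is first offered to the slots, which are filled by Next Fit. If it does not fit in the current slot, or there is none, and an unused slot exists, then the current slot is closed and the item goes into an unused slot, which becomes current.
\item A small item that gets no slot adds its size to the credit. It is packed in a container or, if it is tiny, by Next Fit in bins reserved for tiny items.
\end{itemize}
All items that are not small are packed in containers. This completes the algorithm. For use in Section~\ref{sec:rch}, we also allow outside \emph{deposits} to be added to the credit at moments when it is already positive. Their total is denoted by $E$, and $E=0$ for $\CH$ itself.

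\subsection{Worst-Case Analysis}

We first record the properties of the rates.

\begin{lemma}\label{lem:rates}
\textup{(a)} All rates are nonnegative. For classes $k\ge3$ we have $b+s+e\le Rz$. If $e>0$, then $b=cz$ and $e\le(0.46-0.02k)z$.

\textup{(b)} Red volumes are below $0.261$ in pool $1$, below $2/6.66$ in pool $2$, and in $(1/3,1/2)$ in pool $3$.

\textup{(c)} If $n$ items of a type are in containers, a kind with rate $r$ is used $rn\pm O(1)$ times.
\end{lemma}

\begin{proof}
(a) Nonnegativity is clear when $e=0$. If $e>0$, then $kcz<1$, so $b=cz$ and $s=(1.02k+1.08)z-1>0$. Also $e/z\le k+1-(k-1)c-R=0.46-0.02k$. For $k\ge4$, either $b=1/k\le cz$ and $s=e=0$, or $b+s+e=1-(k-1)cz-e\le Rz$. For $k=3$ we have $b\ge0.305$, so $b+s=1-2b\le0.39\le Rz$.

(b) Doubles of class $k$ occur only for $z<1/((k-1)c+R)$. The denominator is $4.62$, $5.64$, $6.66$, $7.68$ for $k=4,5,6,7$. Singles of class $3$ occur only for $z<5/18$, and singles of class $2$ only for $z<15/34$.

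(c) Each kind is used at most $rn+1$ times. The containers together hold all $n$ items, so these upper bounds imply the lower bounds.
\end{proof}

Let $\Vin$ be the total size of the items in slots, and let $U$ be the sum of $u(x)$ over the unfunded items.

\begin{lemma}\label{lem:slots}
We have $\Vin\le U+O(T)$. If the final credit is positive, then $c\Vin\ge\kappa U-O(T)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rates}(c), the total size of the slots is $\sum 0.84\,b^+(x)\cdot2u(x)\pm O(T)$, summed over the unfunded items. Since $b^+\le1/2$, the first claim follows.

For the second claim, consider the last moment when the credit changed from nonpositive to positive. No unfunded item arrived afterwards. At that moment a small item got no slot, so all slots but at most one were closed. The content of a closed slot plus the first item of the next slot exceeds the size of the closed slot. Thus $2\Vin$ is at least the total size of the slots minus $1$, and
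$c\Vin\ge1.02\cdot0.84\cdot\frac{34}{75}\,U-O(T)\ge\kappa U-O(T)$.
\end{proof}

Consider the final packing. Let $j$ be the first pool with an unmatched red container, and let $a$ be the least volume of an unmatched red container in that pool. If all red containers are matched, put $j=3$ and $a=1/2$. Choose $\theta\in[0,1]$, with $\theta=0$ if all red containers are matched, and give each container a \emph{price}:
\begin{itemize}
\item A blue container has price $1-\theta$ if it is a host of pool $j$ with room at least $a$, and price $1$ otherwise.
\item A red container has price $0$ if it is in a pool before $j$, price $\theta$ if it is in pool $j$ and has volume less than $a$, and price $1$ otherwise.
\end{itemize}
The \emph{price of an item} in a container is the sum of rate times price over the kinds of its type. An item in a slot has price $0$, and any other tiny item $z$ has price $cz$.

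Next choose $\lambda\in[-\kappa,\kappa]$, with $\lambda\ge0$ if the final credit is positive. The \emph{charge} of an item is its price, increased by $\lambda z$ if it is a small item $z$ outside the slots, and decreased by $\lambda u(x)$ if it is a funded item $x$.

\begin{lemma}\label{lem:charge}
The cost of $\CH$ is at most the total charge plus $\lambda E+O(T)$.
\end{lemma}

\begin{proof}
An unmatched red container has price $1$. If $\theta>0$, a host of pool $j$ with room at least $a$ must be matched, since an unmatched red container of volume $a$ exists. Its partner has price at least $\theta$. Hence every bin with containers has total price at least $1$. Every bin reserved for tiny items, except the last, is filled above $50/51=1/c$. By Lemma~\ref{lem:rates}(c), the cost is at most the total price of the items plus $O(T)$.

The credit always exceeds $-1$, so $\lambda$ times the final credit is at least $-1$. This product equals the total charge minus the total price, plus $\lambda E$.
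\end{proof}

Call a weight function $w$ on $(0,1]$ \emph{admissible} if the following holds. Whenever a set of items fits in a bin, and rounding some of them adds $\varepsilon$ to their total size, their weight after rounding is at most $R(1+\varepsilon)$. Define
\[
\varphi(z)=\min\{1,cz\},\qquad
\Delta(z)=\begin{cases} z & z\le1/6,\\ -u(z) & 1/3<z\le2/5,\\ 0&\text{otherwise.}\end{cases}
\]
A function applied to a collection of items denotes the sum over those items. Part (ii) of the next lemma is needed only in Section~\ref{sec:rch}.

\begin{lemma}\label{lem:main}
For every run of $\CH$ there are an admissible $w$ and a number $\lambda\in[-\kappa,\kappa]$ such that

\textup{(i)} the cost is at most the total weight of the rounded items plus $\lambda E+O(T)$;

\textup{(ii)} $w\ge\varphi+\lambda\Delta$, and $w\ge\varphi$ if $\lambda\ge0$.
\end{lemma}

\begin{proof}
We use one observation repeatedly. Suppose that $\lambda\ge0$ and that all containers of a medium item $x$ have price $1$. Then $x$ has price $b+s=1-b$. Since $\lambda\le\kappa$, its charge is at most
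\begin{equation}\label{eq:med}
0.44+(c-\lambda)u\quad\text{if $x$ is flexible, funded or not.}
\end{equation}
If $x$ is not flexible, its charge is at most $\max\{1/2,\,0.44+cu\}\le0.542$, whatever the sign of $\lambda$.

\medskip\noindent\textbf{Case 1: $j\le2$.}
Take $\theta=1$ if $j=1$ and $\theta=0.65$ if $j=2$. Take
\[
\lambda=\max\{0,\ 2.58-0.68/a\},\qquad w(z)=Rz .
\]
By Lemma~\ref{lem:rates}(b), $\lambda=0$ if $j=1$, and $\lambda<0.316$ if $j=2$. Admissibility is immediate, and (ii) holds because $c+\kappa<R$. We show that every item $z$ has charge at most $Rz$, which gives (i) by Lemma~\ref{lem:charge}.

A large item with room at least $a$ has charge at most $1-0.22=R/2$. Any other large item has size above $0.69$ and charge $1\le Rz$.

Consider a medium item $x$ whose blue containers have room $2u\ge a$. Its charge is at most $1-b-f\theta b$, where $f$ is the share of pool $j$. For an unfunded item this is at most $1-1.06\cdot\frac{34}{75}$, and otherwise it is at most $1-1.325\cdot0.39$. Both numbers are below $0.52=R/3$. Now let $2u<a$. If $x$ is not flexible, then $0.542\le Rx$. If it is flexible, then $(2.58-\lambda)u\le(0.68/a)(a/2)=0.34$, so \eqref{eq:med} is at most $0.78-1.56u=Rx$.

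Lemma~\ref{lem:rates}(a) handles classes $3,4,5$. If $j=1$, it handles the other classes too, and tiny items have charge at most $cz$.

It remains to treat small items when $j=2$. Pool $1$ now has price $0$, so the charge is at most $(c+\lambda)z\le Rz$ unless $z$ is in class $6$ and $e>0$. In that case, if $2z<a$, the charge is at most $(c+0.34\theta+\lambda)z<1.557z$. If $2z\ge a$, then $\lambda\le2.58-0.34/z$, and the charge is at most
\[
cz+(1-6.66z)+(2.58z-0.34)=0.66-3.06z\le1.56z ,
\]
because $z>1/7$.

\medskip\noindent\textbf{Preparation for $j=3$.}
Now $a>1/3$, and red containers of pools $1$ and $2$ have price $0$. We will choose $\theta\le1/2$. Give a large item weight $1-0.44\theta$ if its room is at least $a$, and weight $1$ otherwise. This equals its charge. It is also at least $\varphi(z)$, since room at least $a$ implies $cz<0.68$. Give a small item weight $(c+\lambda)z$, which bounds its charge and is between $0.64z$ and $1.4z$. Items of classes $3,4,5$ have charge at most $1.4z$ by Lemma~\ref{lem:rates}(a). A medium item $x<a$ has price $b+\theta s=\theta+(1-2\theta)b$.

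The items sharing a bin with a large item, which we call its \emph{companions}, have true total size below $1/2$. They include at most two items that are not small, and at most one of class $2$ or $3$. If one companion is medium, all others are small. Rounding preserves these facts. For admissibility it suffices to check three conditions.
\begin{itemize}
\item[(A)] $w(z)\le1.4z$ for $z\le1/3$, and $w(x)\le1.4x+0.08$ for medium $x$. A bin without a large item then weighs at most $1.4+2\cdot0.08=R$.
\item[(B)] Companions of total size at most $a$ weigh at most $0.56$.
\item[(C)] Companions of total size at most $1/2$ weigh at most $0.56+0.44\theta$.
\end{itemize}
In each check below, the bound on the total size enters only through a linear term with coefficient at most $1.4$. An excess of $\varepsilon$ from rounding therefore adds at most $1.4\varepsilon$, and we omit it. In particular, a medium item $x\ge a$ in (B) is treated as the only companion.

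\medskip\noindent\textbf{Case 2: $j=3$ and $a\le2/5$.}
Take
\[
(\theta,\lambda,m)=\begin{cases}(1/2,\ 0.38,\ 41/75)& a\le3/8,\\ (1/3,\ 0.06,\ 0.56)& a>3/8.\end{cases}
\]
Put $w(z)=1.4z$ in classes $3,4,5$. For medium items put $w(x)=m$ if $x\ge a$, and $w(x)=\theta+(1-2\theta)b^+(x)$ if $x<a$. The latter lies in $[34/75,1/2]$. These weights bound the charges; for $x\ge a$ use \eqref{eq:med} with $u<1/6$ or $u<1/8$, respectively. This gives (i). Every medium item weighs at least $cx$, which gives (ii). Condition (A) holds because $m\le1.4a+0.08$.

For (B), companions without a medium item weigh at most $1.4a\le0.56$, and a medium item $x\ge a$ weighs $m\le0.56$. With a medium item $x<a$, the weight is at most $w(x)+(c+\lambda)(a-x)$, which decreases in $x$. At $x=1/3$ it is at most $0.5+1.4/24$ in the first range of $a$, and at most $0.485+1.08/15$ in the second. Both numbers are below $0.56$.

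For (C) with $a\le3/8$, condition (A) bounds the weight by $0.7+0.08=0.56+0.44\theta$. For $a>3/8$ we have $0.56+0.44\theta>0.706$. The weight is at most $0.7$ without a medium item, at most $0.56+1.08/8=0.695$ with a medium item $x\ge a$, and at most $0.5+1.08/6=0.68$ with a medium item $x<a$.

\medskip\noindent\textbf{Case 3: $j=3$ and $a>2/5$.}
This case includes the packings in which every red container is matched. Put $t=1/2-a\in[0,0.1)$ and $\theta=2.5t$. Take $\lambda=0$ if the final credit is positive, and $\lambda=-(1-2\theta)\kappa$ otherwise. Define
\[
w(z)=\begin{cases}
cz+\min\{0.76t,\ 0.38z\} & \text{classes $4$ and $5$},\\
cz+\beta & \text{class $3$},\\
\theta+(1-2\theta)(0.56-cu)-\lambda u & \text{medium, } z<a,\\
0.542 & \text{medium, } z\ge a.
\end{cases}
\]

Consider an item of class $4$ or $5$. If $2z<a$, its doubles contribute $\theta e\le0.076\,\theta=0.19t$ to its price. Otherwise it is in class $4$, and they contribute $e\le\max\{0,1-2.31a\}\le0.76t$. Also $e\le0.38z$, so its weight bounds its charge. The same is clear for class $3$ and for medium items that are not flexible.

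All flexible items are smaller than $a$. If the final credit is nonpositive, their charge equals their weight, whether they are funded or not. If it is positive, the same holds for funded items, while the charge of an unfunded item exceeds its weight by at most $\kappa u$. The total excess is at most $\kappa U\le c\Vin+O(T)$ by Lemma~\ref{lem:slots}. It is covered by the items in slots, which have charge $0$ and weight $c\Vin$. This proves (i).

For a medium item $x<a$, we have
\[
w(x)+\lambda u=cx+\theta(1-2cx)+(1-2\theta)\beta\ge cx ,
\]
since $\theta\le1/4$ and $1-2cx\ge-0.02$. With the definitions of the other weights, this gives (ii). Such an item also satisfies $w(x)\le\max\{1/2,b^+(x)\}\le1.4x+0.08$, and (A) follows.

We check (B) and (C) together, noting that $0.44\theta=1.1t$.
\begin{itemize}
\item Without a medium item, the companions weigh at most $c$ times their size plus $\max\{0.05+0.76t,\ 1.52t\}\le0.05+1.02t$. This is at most $0.56$ for size $1/2-t$, and at most $0.56+1.02t$ for size $1/2$.
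\item With a medium item $x\ge a$, they weigh $0.542$ in (B) and at most $0.542+1.02t$ in (C).
\item With a medium item $x<a$, their weight in (C) is at most
\[
w(x)+(c+\lambda)u=0.56+\theta(2cu-0.12)\le0.56+0.55t .
\]
In (B) the space for small items is smaller by $t$, which lowers this bound by at least $0.64t$.
\end{itemize}
Both conditions hold in every instance.
\end{proof}

\begin{theorem}\label{thm:ch}
For every sequence $\sigma$, $\CH(\sigma)\le1.56\,\OPT(\sigma)+O(\sqrt{\OPT(\sigma)})$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:main} with $E=0$, and sum the admissibility bound over the bins of an optimal packing. The rounding increments total $O(T)$, and $V\le\OPT(\sigma)$.
\end{proof}

\section{Refined Credit Harmonic}\label{sec:rch}

We obtain average-case guarantees by alternating between a worst-case algorithm $A$ and an average-case algorithm $B$. For $i=1,2,\dots$, \emph{trial} $i$ gives the arriving items to a fresh copy of $B$, which uses its own bins. A test is evaluated after each item, and the trial ends when the test fails. Then \emph{pause} $i$ gives the arriving items to $A$ until their total size is at least $i^2$. A single run of $A$ continues through all pauses.

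This scheme has two useful properties. First, there are $O(\OPT(\sigma)^{1/3})$ trials, so the sum of their indices is $O(\OPT(\sigma)^{2/3})$. Second, the destination of an item is decided before the item is seen. On independent samples from $\mu$, each trial therefore receives fresh independent samples from $\mu$, and so does $A$.

For $\RCH$ we take $A=\CH$, and we let $B$ be the randomized online algorithm of Rhee and Talagrand \cite{RT}. It knows neither $\mu$ nor $n$. For a universal constant $K$, it satisfies $B(\sigma_n)\le\OPT(\sigma_n)+K\sqrt n\log^{3/4}n$ with probability at least $1-K\exp(-(\log n)^{3/2}/K)$. By the Borel--Cantelli lemma and the subadditive ergodic theorem,
\begin{equation}\label{eq:rt}
B(\sigma_n)/n\to\gamma(\mu)\quad\text{almost surely.}
\end{equation}

Let $P$ denote the items of trial $i$ so far, with their true sizes, and put $\Delta(P)^+=\max\{0,\Delta(P)\}$.
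\begin{itemize}
\item If the credit of $\CH$ is positive when the trial starts, the trial is \emph{lenient}. Its test is $B(P)\le\varphi(P)+i$. When it ends, $\Delta(P)^+$ is deposited in the credit.
\item Otherwise the trial is \emph{strict}. Its test is $B(P)\le\varphi(P)-\Delta(P)^++i$, and there is no deposit.
\end{itemize}

\subsection{Worst-Case Analysis}

\begin{theorem}\label{thm:rchw}
For every sequence $\sigma$, $\RCH(\sigma)\le1.56\,\OPT(\sigma)+O(\OPT(\sigma)^{2/3})$.
\end{theorem}

\begin{proof}
If the input ends during a lenient trial, make its deposit at that point. Take $w$ and $\lambda$ from Lemma~\ref{lem:main} for the run of $\CH$. We claim that trial $i$, with items $P$ and deposit $E_P$, satisfies
\[
B(P)+\lambda E_P\le w(P)+i+2 .
\]
The test held before the last item, so it is violated by at most $2$. For a lenient trial with $\Delta(P)\ge0$, the claim follows from $w\ge\varphi+\lambda\Delta$. In the other cases $E_P=0$. If $\lambda\ge0$, use $w\ge\varphi$. If $\lambda<0$, then $\lambda\Delta(P)\ge-\Delta(P)^+$, and we use $w\ge\varphi+\lambda\Delta$ again.

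Add these inequalities to Lemma~\ref{lem:main}(i). The deposits cancel, so the cost is at most the total weight of all items plus $O(\OPT(\sigma)^{2/3})$. Admissibility completes the proof.
\end{proof}

\subsection{Average-Case Analysis}

\begin{theorem}\label{thm:rcha}
If $\gamma(\mu)<\Ex_\mu\varphi(z)$, then $\RCH$ has average ratio $1$ on $\mu$. In particular, it has average ratio $1$ on every perfectly packable distribution.
\end{theorem}

\begin{proof}
By \eqref{eq:rt} and the strong law of large numbers, $\sup_n(B(\sigma_n)-\varphi(\sigma_n))$ is finite almost surely. Hence the probability that a lenient trial $i$ ever ends, given the past, tends to $0$ as $i\to\infty$. If $\Ex\Delta(z)\le0$, then $\Delta(\sigma_n)^+=o(n)$ almost surely, and the same holds for strict trials.

Suppose instead that $\Ex\Delta(z)>0$, and let $S$ be the items given to $\CH$ so far. Rounding never decreases $\Delta$. The credit is therefore at least $\Delta(S)-\Vin+U$, which is at least $\Delta(S)-O(\sqrt{|S|})$ by Lemma~\ref{lem:slots}. If there are infinitely many trials, this tends to infinity almost surely, so all but finitely many trials are lenient.

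In both cases, almost surely some trial never ends. Then $\RCH(\sigma_n)/n\to\gamma(\mu)$ by \eqref{eq:rt}, and the expectations converge because the cost is at most $n$.

Finally, $\varphi(z)>z$ for $z<1$. So every perfectly packable distribution satisfies the hypothesis, except the point mass at $1$, on which every algorithm is optimal.
\end{proof}

With this average-case guarantee, the ratio $1.56$ is within $0.0045$ of the best possible.

\begin{theorem}\label{thm:lb}
An online algorithm with average ratio $1$ on every perfectly packable distribution has competitive ratio at least $14/9$. This also holds for the expected cost of a randomized algorithm.
\end{theorem}

\begin{proof}
Fix an integer $q\ge1$, and put $K=6q+1$ and $\varepsilon=1/(12K)$, so that $q/K=1/6-2\varepsilon$. For even $n$, present $qn$ items of size $1/K$, then $n$ items of size $1/3+\varepsilon$, then $n$ items of size $1/2+\varepsilon$. The optimum is at most $n/2$ after the second batch and at most $n$ after the third.

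The point mass at $1/K$ is perfectly packable, so the expected waste on the first batch is $o(n)$. Let $N$ be the number of bins that then have free space below $1/3$. We have $\Ex N\ge qn/K-o(n)$, and these bins receive no further items. Let $y$ be the number of bins that receive two items of the second batch. The cost is at least $N+n-y$ after the second batch and at least $N+y+n$ after the third. Adding these bounds shows that the competitive ratio $r$ satisfies $3r/2\ge2+2q/K$. Letting $q\to\infty$ gives $r\ge14/9$.
\end{proof}

\section{Optimal Waste for an Arbitrary Algorithm}

Let $A$ be any online algorithm. Let $B$ now be Shor's online algorithm \cite{Shor91}, whose expected waste on $n\ge2$ uniform items is $O(f(n))$, where $f(n)=\sqrt{n\log n}$. For a collection $P$ of $t$ items define
\[
D(P)=\sup_{0\le x\le1}\bigl|\,|\{z\in P:z\le x\}|-tx\,\bigr| .
\]
The algorithm $A^*$ alternates trials and pauses as in Section~\ref{sec:rch}. The test in trial $i$ is
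\[
B(P)\le0.7t+i\qquad\text{and}\qquad D(P)\le t^{3/4}+i .
\]

\subsection{Worst-Case Analysis}

The items of a trial must raise the optimum by enough to pay for themselves, whatever the other items are. This follows from a standard exchange argument (compare \cite{MT}).

\begin{lemma}\label{lem:pair}
If $x+y\ge1$, then $\OPT(S\cup\{x,y\})\ge\OPT(S)+1$ for every collection $S$.
\end{lemma}

\begin{proof}
Take an optimal packing of $S\cup\{x,y\}$. If $x$ and $y$ share a bin, that bin contains nothing else. Otherwise, the other items in the bin of $x$ have total size at most $1-x\le y$ and can take the place of $y$. Either way, deleting $x$ and $y$ frees a bin.
\end{proof}

\begin{lemma}\label{lem:star}
The competitive ratio of $A^*$ is at most that of $A$.
\end{lemma}

\begin{proof}
Let $z_1\le\dots\le z_t$ be the items $P$ of trial $i$, and put $D=D(P)$. Then $z_h\ge(h-D)/t$. Pairing indices that sum to $t+\lceil2D\rceil$ gives $m_i\ge t/2-D-1$ disjoint pairs, each of total size at least $1$. Since the test held before the last item,
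\[
B(P)\le0.7t+i+1\le0.75t-1.5\,t^{3/4}+O(i)\le1.5\,m_i+O(i).
\]
Let $S$ be the items given to $A$. Lemma~\ref{lem:pair} gives $\OPT(\sigma)\ge\OPT(S)+\sum_i m_i$. Let $r$ be any number larger than the competitive ratio of $A$. Then $r\ge3/2$ \cite{Yao}, and so
\[
A^*(\sigma)\le r\,\OPT(S)+r\sum_i m_i+O(\OPT(\sigma)^{2/3})\le r\,\OPT(\sigma)+O(\OPT(\sigma)^{2/3}).\qedhere
\]
\end{proof}

\subsection{Average-Case Analysis}

\begin{theorem}\label{thm:uni}
For every online algorithm $A$, the algorithm $A^*$ has competitive ratio at most that of $A$, and expected waste $O(\sqrt{n\log n})$ on the uniform distribution. Moreover, $A^*$ has average ratio $1$ on every distribution on which $A$ does.
\end{theorem}

\begin{proof}
The first claim is Lemma~\ref{lem:star}. Let the items be uniform, and suppose that a trial ends at a length in $[t,1.2t]$, where $t\ge2$. Imagine its copy of $B$ continuing to length $\lfloor1.2t\rfloor$. One of three events must occur:
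\begin{itemize}
\item The total size at that length exceeds $0.65t$. This has probability $e^{-\Omega(t)}$.
\item The waste at that length exceeds $0.05t$. This has probability $O(f(t)/t)$ by Markov's inequality.
\item At some length $h\in[t,1.2t]$ we have $D>h^{3/4}$. For each $h$ this has probability at most $2e^{-2\sqrt h}$ by the Dvoretzky--Kiefer--Wolfowitz inequality \cite{Massart}.
\end{itemize}
So the trial ends in this range with probability $O(f(t)/t)$.

Trial $i$ cannot end before length $i+1$. Sum the preceding bound over $t=(i+1)1.2^h$, $h\ge0$. The probability that trial $i$ ends, given that it starts, is $O(f(i+1)/(i+1))$, which tends to $0$. Hence the probability $p_i$ that trial $i$ starts decays at least geometrically.

Condition on the start of trial $i$. If it ends within the input, its waste is at most its length, and the same geometric sum bounds the expected contribution by $O(f(n))$. If it is still running at the end, the expected contribution is $O(f(n))$ by the guarantee for $B$. Pause $i$ has expected length $O(i^2)$, and the waste of $A$ is at most the number of items it receives. The total expected waste is therefore $\sum_i p_i\,O(f(n)+i^2)=O(f(n))$.

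Now let $\mu$ be any other distribution, and choose $x$ with $\mu((0,x])\ne x$. By Hoeffding's inequality, trial $i$ survives to a length $t\ge C_\mu i$ with probability $e^{-\Omega_\mu(t)}$, for a suitable constant $C_\mu$. Its expected length is thus $O_\mu(i)$. Only $O(n^{1/3})$ trials start, so they receive $O_\mu(n^{2/3})$ items in expectation. The algorithm $A$ receives a prefix, of length at most $n$, of a sequence of independent samples from $\mu$. Hence $\Ex A^*(\sigma_n)\le\Ex A(\sigma_n)+o(n)$.
\end{proof}

\begin{corollary}\label{cor}
The algorithm $\RCH^*$ has competitive ratio at most $1.56$, expected waste $O(\sqrt{n\log n})$ on the uniform distribution, and average ratio $1$ on every perfectly packable distribution.
\end{corollary}

\section{Discussion}

For the uniform distribution, Theorem~\ref{thm:uni} and Shor's lower bound settle the relation between the two measures. Optimal waste costs nothing in the worst case, and any future improvement of the competitive ratio will carry over.

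We have not determined the optimal competitive ratio, which now lies in $[1.54278,\,1.56]$. For algorithms with average ratio $1$ on all perfectly packable distributions, it lies in $[14/9,\,1.56]$, and we do not know whether $14/9$ can be attained. One obstacle in our analysis is the bin with two items near $5/14$ and two near $1/7$, which is tight in Case~1 of Lemma~\ref{lem:main}. A second credit, governing the doubles of class $6$, might help there. By Theorem~\ref{thm:lb}, extending Theorem~\ref{thm:uni} to all perfectly packable distributions would raise the general lower bound to $14/9$.

Theorem~\ref{thm:rcha} does not cover distributions whose optimal packings leave substantial empty space. For these, the gaps in the bins of a trial would have to be reused after the trial ends. Whether ratio $1.56$ is compatible with average ratio $1$ on every distribution remains open.

\end{document}
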